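\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf e}
\newcommand{\rd}{{\rm d}}
\newcommand{\ol}{\overline}
\newcommand{\claim}[1]{\medskip\noindent\fbox{Claim #1}\ :}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Localization at high energies]{Localization at high energies for almost periodic potentials with jump discontinuities and $\delta$-interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study one-dimensional Schr\"odinger operators with identical $\delta$-interactions or jump discontinuities on a quasi-periodically modulated lattice. If the number of frequencies exceeds an absolute constant, then for almost every analytic modulation the Lyapunov exponent is positive at all large energies and has the same asymptotics as for randomly placed scatterers. The high-energy spectrum is then pure point with exponentially decaying eigenfunctions. For $\delta$-interactions the asymptotics hold in the mean from three frequencies on. With one frequency, the exponent vanishes on the high-energy spectrum.
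\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

An almost periodic Schr\"odinger operator may behave like a periodic operator or like a random one, and a central task of the theory is to decide which happens where. In one dimension the decisive quantity is the Lyapunov exponent $L(E)$, the growth rate of solutions at energy $E$. For analytic quasi-periodic potentials with Diophantine frequencies, positive exponents and localization are found at large coupling \cite{FSW,SS,BG}. At high energy the potential is a weak perturbation, and the spectrum is purely absolutely continuous, whatever the number of frequencies \cite{DS,El}. A random potential, in contrast, localizes at all energies \cite{PF}.

The companion of $L(E)$ is the rotation number of Johnson and Moser \cite{JM}. Damanik, Zhang and Zhou \cite{DZZ} constructed it for potentials with jump discontinuities and $\delta$-interactions on an almost periodic point set, as a first step towards the spectral analysis of these operators. Some quasi-periodic $\delta$-interactions have been analyzed by reduction to lattice operators \cite{BFLT,KN}, and modulated positions have a long history in physics \cite{LJ}. Here we ask whether the classical high-energy picture survives in the class of \cite{DZZ}. We show that it can fail completely, even for arbitrarily small analytic modulations of the periodic Kronig--Penney model.

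Our operators act in $L^2(\R)$ and are given by
\begin{equation}\label{H}
H_\theta=-\frac{\rd^2}{\rd x^2}+\sum_{n\in\Z}\mu(x-x_n),\qquad x_n=n+a(\theta+n\alpha),\quad\theta\in\T^d .
\end{equation}
The scatterer is $\mu=v\delta+q$, where $v\in\R$ and the real function $q$ is supported in $[-1/4,1/4]$ and Lipschitz on each side of $0$. We put $\jmath=q(0+)-q(0-)$ and assume $(v,\jmath)\ne(0,0)$. The \emph{modulation} $a:\T^d\to\R$ satisfies $\|a\|_\infty<1/4$, so that the scatterers do not overlap. The numbers $1,\alpha_1,\dots,\alpha_d$ are rationally independent. We write $\alpha\in{\rm DC}(\xi)$ if $\|n\alpha\|\ge c|n|^{-\xi}$ for some $c>0$ and all $n\neq0$. Almost every $\alpha$ has this property when $\xi>1/d$.

The words ``almost every modulation'' refer to any of the following measures. A \emph{Gaussian modulation} is the sum of a fixed real Lipschitz function $a_0$ and a centered Gaussian field with covariance
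\begin{equation}\label{gauss}
\sum_{m\in\Z^d}\tau_m^2e^{2\pi im\cdot(y-y')},\qquad \tau_{-m}=\tau_m\ge\tau e^{-\sigma|m|},\quad\sum_m|m|\tau_m<\infty,
\end{equation}
where $\tau,\sigma>0$. If $a_0$ is analytic and $\tau_m=\tau e^{-\sigma|m|}$, then $a$ is almost surely analytic. We prove the following results.

\begin{itemize}
\item Let $d\ge d_0$, an absolute constant, and $\alpha\in{\rm DC}(2/d)$. For almost every modulation, as $E\to\infty$ with no exceptional energies,
\[
L(E)\sim\frac{v^2}{8E}\quad\text{if }v\ne0,\qquad L(E)\sim\frac{\jmath^2}{32E^2}\quad\text{if }v=0 .
\]
For almost every $\theta$, the spectrum of $H_\theta$ on a half-line $[E_0,\infty)$ is pure point, with exponentially decaying eigenfunctions (Theorems \ref{main} and \ref{loc}).
\item For pure $\delta$-interactions and almost every $\alpha$, the first formula holds in the mean over the energy as soon as $d\ge3$ (Theorem \ref{three}).
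\item For $d=1$, every irrational $\alpha$ and every analytic $a$, the exponent vanishes on the spectrum at high energies (Theorem \ref{one}).
\end{itemize}

The formulas above are those for independently placed scatterers. Weak-coupling asymptotics of this type are known for random potentials \cite{PF} and for strongly mixing dynamics \cite{CS,BS}. We know of no earlier case with analytic data over a Diophantine rotation. On the lattice, Avila and Damanik \cite{AD} obtain uniformly positive exponents for a dense set of merely continuous sampling functions. In the weighted model of \cite{DLYY}, which is localized at high energy, the energy acts as a large coupling. In \eqref{H} the reflection amplitude of a scatterer tends to zero.

There is a simple heuristic for the role of $d$ when $v\ne0$. At energy $k^2$ the function $e^{2ika}$ has about $k^d$ Fourier modes of size $k^{-d/2}$. They produce resonances in $k$ of width $k^{-1-d/2}$ at mutual distance $k^{-d}$, and these overlap when $d>2$. We do not decide the case $d=2$. Our constant $d_0$ is very large, and we have not tried to optimize it.

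The proof first computes the exponent slightly off the real axis, by Gaussian integration by parts and concentration. It then returns to the real axis through the Thouless formula, which requires a modulus of continuity for the rotation number at every scale. Varying the sampling function to obtain such Wegner estimates is an idea of Chan \cite{Ch} and Chulaevsky \cite{Chu}, who work at large coupling. Our estimate for matrix products is a discrete form of a basic lemma of rough path theory \cite{Ly,Da}, and the integration by parts is in the spirit of Stein's method \cite{St}.

Section \ref{s2} reduces \eqref{H} to a Szeg\H{o} cocycle. Section \ref{s3} contains deterministic estimates for its products, and Section \ref{s4} shows that its phases imitate independent variables. Complex spectral parameters are treated in Section \ref{s5} and the rotation number in Section \ref{s6}. The theorems are stated and proved in Section \ref{s7}.

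\medskip
We use the following conventions.
\begin{itemize}
\item $\T=\R/\Z$, $\be(t)=e^{2\pi it}$, $\theta_n=\theta+n\alpha$, $|m|=\max_j|m_j|$, and $\|y\|=\max_j{\rm dist}(y_j,\Z)$.
\item $\mathcal T_\Lambda$ is the space of trigonometric polynomials with frequencies $|m|\le\Lambda$.
\item Intervals $I,J$ are intervals of integers. Dyadic ones have the form $[j2^l,(j+1)2^l)$.
\item $\E$ is expectation over the Gaussian variables, and $\int$ without a differential is integration over $\theta$.
\item Constants $c,C>0$ may depend on $d,\alpha,\mu$ and the law of $a$. Constants in exponents, as in $k^C$, are absolute.
\end{itemize}

\section{Reduction to Szeg\H{o} Cocycles}\label{s2}

\subsection{Transfer Matrices}

On each side of the support of $\mu$, a solution of $-\psi''+\mu\psi=k^2\psi$ has the form $c_1e^{ikx}+c_2e^{-ikx}$. The two coefficient vectors are related by a matrix $\left(\begin{smallmatrix}\mathsf a&\mathsf b\\ \bar{\mathsf b}&\bar{\mathsf a}\end{smallmatrix}\right)$ of determinant one. Put
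\[
\eps=|\mathsf b/\mathsf a|,\qquad\omega=2k+2\arg\mathsf a .
\]
The Born series shows that $\mathsf a,\mathsf b$ have bounded derivatives for $k\ge1$, that $\mathsf a=1+O(1/k)$, and that $\mathsf b=(2ik)^{-1}\int e^{-2ikx}\rd\mu(x)+O(k^{-2})$. If $v=0$, the Riemann--Lebesgue lemma shows that the error is $o(k^{-2})$ and that the integral equals $(\jmath+o(1))/(2ik)$. Thus
\begin{equation}\label{eps}
\eps\sim\frac{|v|}{2k}\quad\text{if }v\ne0,\qquad\eps\sim\frac{|\jmath|}{4k^2}\quad\text{if }v=0 .
\end{equation}
We always take $k\ge k_1$, where $k_1$ is so large that $\eps$ is small, $ck^{-2}\le\eps\le Ck^{-1}$, and $\eps,\omega$ are Lipschitz in $k$.

Introduce an auxiliary spectral parameter $\lambda$ and the Szeg\H{o} cocycle
\begin{equation}\label{stat}
\mathsf A_\lambda(\theta)=\begin{pmatrix}e^{i(\omega+\lambda)}&0\\0&1\end{pmatrix}\begin{pmatrix}1&\eps e^{-2ika(\theta)}\\ \eps e^{2ika(\theta)}&1\end{pmatrix},
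\end{equation}
with Lyapunov exponent $\gamma(\lambda)$. It is defined for every real continuous $a$. For a solution of $H_\theta\psi=k^2\psi$, consider the coefficient vector just before the $n$th scatterer. Multiply its entries by unimodular factors, so that $c_1/c_2$ is multiplied by $e^{2ikn+i\arg(\mathsf a/\mathsf b)}$. With a suitable common factor, the resulting vectors satisfy
\begin{equation}\label{rec}
c(n+1)=(1-\eps^2)^{-1/2}\mathsf A_0(\theta_n)\,c(n).
\end{equation}
The mean spacing of the $x_n$ is one, so
\begin{equation}\label{L}
L(k^2)=-\tfrac12\log(1-\eps^2)+\gamma(0).
\end{equation}

In the frame rotating with angle $n\omega$, the steps of \eqref{stat} become
\[
A_n=\begin{pmatrix}e^{i\lambda}&0\\0&1\end{pmatrix}(1+U_n),\qquad U_n=\eps\begin{pmatrix}0&\bar z_n\\ z_n&0\end{pmatrix},
\]
where $z_n=e^{i\phi_n}$ and $\phi_n=2ka(\theta_n)+n\omega$. Let $A_I$ be the ordered product over $I$. For $\im\lambda\ge0$, each $A_n$ and its transpose preserve the cone $|c_1|\le|c_2|$. Writing $A_{[0,n)}(0,1)^T=P_n\,(r_n,1)^T$, we therefore have
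\begin{equation}\label{P}
|r_n|\le e^{-\im\lambda},\quad \log P_n=\sum_{j<n}\log(1+\eps z_jr_j),\quad |P_n|\le\|A_{[0,n)}\|\le C|P_n| .
\end{equation}

\subsection{Rotation Number}

For real $\lambda$, each step acts on the circle $c_1/c_2=e^{i\vartheta}$. We lift this action to $\R$ as a map close to the identity, followed by the translation by $\omega+\lambda$ (by $\lambda$ in the rotating frame). Let $G_I$ be the composition over $I$.

Given boundary phases $\vartheta_0,\vartheta_1$, call $\lambda$ an \emph{eigenvalue} of $I$ with \emph{label} $j$ if $G_I(\vartheta_0)=\vartheta_1+2\pi j$. There are $|I|$ eigenvalues $t_j$ in $(-\pi,\pi]$. By monotonicity, if every step changes by at most $t$ in the supremum norm, then every eigenvalue moves by at most $t$.

Let $n_I(t)$ count the eigenvalues in $[-t,t]$, and call $I$ \emph{$t$-resonant} if $n_I(t)>0$. A lift $G$ of a circle homeomorphism satisfies $|G(x)-x-G(y)+y|<2\pi$. Hence $n_I(t)$ changes by $O(1)$ with the frame or the boundary phases, and it is additive in $I$ up to $O(1)$ per cut.

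The rotation number $\rho(\lambda)=\lim G_{[0,n)}(0)/n$ exists uniformly in $\theta$ and is continuous \cite{JM,He}. So the normalized counting measures converge, uniformly in $\theta$, to $\nu=\rd\rho/2\pi$. For every $N$,
\begin{equation}\label{dos}
D(t):=\nu([-t,t])\le\frac1N\int\bigl(n_{[0,N)}(t)+C\bigr).
\end{equation}

Let $f_I(\lambda)$ be the Wronskian, at the right endpoint, of the solutions with boundary values $(e^{i\vartheta_0},1)^T$ and $(e^{i\vartheta_1},1)^T$. It is a polynomial of degree $|I|$ in $e^{i\lambda}$, and evaluation at $e^{i\lambda}=0$ gives
\begin{equation}\label{f}
|f_I(\lambda)|=(1+O(\eps))\prod_j|1-e^{i(\lambda-t_j)}| .
\end{equation}
The corresponding Thouless formula \cite[Section 10.5]{Si} reads
\begin{equation}\label{thou}
\gamma(\lambda)=\int\log|1-e^{i(\lambda-t)}|\,\rd\nu(t),\qquad\im\lambda\ge0 .
\end{equation}

\begin{lemma}\label{lthou}
Let $0<\eta\le1$ and $\Delta=\eta+|\gamma(i\eta)|+|\gamma(2i\eta)|$. Then
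\[
D(\eta)\le C\Delta,\qquad|\gamma(0)|\le C\Delta+\int_0^\eta D(t)\frac{\rd t}t .
\]
\end{lemma}

\begin{proof}
By \eqref{thou}, $\tilde\gamma(\eta):=\gamma(i\eta)+\eta/2$ equals $\frac12\int\log(4\sinh^2\frac\eta2+4\sin^2\frac t2)\,\rd\nu(t)$. Put $Q=\int\eta^2(\eta^2+t^2)^{-1}\rd\nu(t)$. Comparison of the integrands gives $\tilde\gamma(2\eta)-\tilde\gamma(\eta)\ge cQ\ge cD(\eta)/2$ and
\[
0\le\tilde\gamma(\eta)-\gamma(0)\le CQ+\int_{|t|<\eta}\log\frac\eta{|t|}\,\rd\nu(t).
\]
Both assertions follow.
\end{proof}

\section{Products of Weak Scatterers}\label{s3}

\subsection{Second-Order Expansion}

In this subsection the $U_n$ are arbitrary elements of a unital Banach algebra, and $A_I$ is the ordered product of the $1+U_n$. For dyadic $I$ put
\[
S_1(I)=\sum_{n\in I}U_n,\quad S_2(I)=\sum_{n,n'\in I,\ n'<n}U_nU_{n'},\quad\mathcal N(I)=\|S_1(I)\|+\|S_2(I)\|^{1/2}.
\]
For dyadic $J$ let
\[
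V(J)=\sum_{I\subset J\text{ dyadic}}(|J|/|I|)^{1/10}\mathcal N(I)^3 .
\]

\begin{lemma}\label{sew}
There is an absolute constant $c_0>0$ such that $V(J)\le c_0$ implies
\[
\|A_J-1-S_1(J)-S_2(J)\|\le100\,V(J),\qquad\|A_I-1\|\le CV(J)^{1/3}
\]
for every interval $I\subset J$.
\end{lemma}

\begin{proof}
The remainder $R=A_J-1-S_1-S_2$ vanishes if $|J|=1$. Otherwise let $J',J''$ be the left and right halves of $J$, and put $W=V(J')+V(J'')$. Then $V(J)\ge2^{1/10}W$, and
\[
R=R'+R''+S_1''S_2'+S_2''S_1'+S_2''S_2'+R''(A_{J'}-1)+(S_1''+S_2'')R'.
\]
By induction, $\|R\|\le(100+3+Cc_0^{1/3})W\le100\cdot2^{1/10}W$.

For dyadic $I\subset J$ this gives $\|A_I-1\|\le CV(I)^{1/3}\le C(|I|/|J|)^{1/30}V(J)^{1/3}$. A general interval is a union of at most two dyadic intervals of each length.
\end{proof}

\subsection{Windows}

Let $k$ be large and let $B$ be a power of two with $\log k\le B\le k^{1/100}$. Define powers of two $M$ and $N$ by
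\begin{equation}\label{scales}
\ell:=M\eps^2\in\Bigl(\frac1{2B},\frac1B\Bigr],\qquad N=B^4M\le k^5 .
\end{equation}
The $B^4$ dyadic intervals $J\subset[0,N)$ of length $M$ are called \emph{windows}. For any interval $I$ put
\[
X_I=\eps\sum_{n\in I}z_n,\qquad X_I'=\eps^2\sum_{n,n'\in I,\ n'<n}z_n\bar z_{n'},\qquad w_I=(\eps^2|I|)^{2/5}.
\]
For a complex sequence $u$, let $[u]$ be the least constant such that
\begin{equation}\label{semi}
\Bigl|\sum_{n\in I}u_n\Bigr|\le[u]\,w_I,\qquad\Bigl|\eps\sum_{n,n'\in I,\ n'\lessgtr n}u_nz_{n'}^{\pm1}\Bigr|\le[u]\,w_I^2
\end{equation}
for all dyadic $I$ contained in a window, both orders and both signs. This is a seminorm. For a complex sequence $h$ put
\[
Y=[\eps z],\qquad Y(h)=[\eps hz]+[\eps h\bar z],\qquad\partial_h=\sum_nh_n\frac\partial{\partial\phi_n}.
\]
A function $h$ on $\T^d$ is identified with the sequence $h_n=h(\theta_n)$.

\begin{lemma}\label{win}
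There is a power of two $M'\le M$ with $M/M'\le C(1+Y)^{5/2}$ such that, for $\lambda=O(1/(BM))$ and every dyadic $J'\subset[0,N)$ of length $M'$,
\[
\|A_I-1\|\le\tfrac1{10}\quad(I\subset J'),\qquad\|\partial_hA_{J'}\|\le CY(h1_{J'}).
\]
The first bound persists if each $A_n$ is changed by $O(1/(BM))$. If $Y\le1$, we may take $M'=M$, and at $\lambda=0$ every window satisfies
\begin{equation}\label{exp}
A_J=\begin{pmatrix}1+\ol{X_J'}&\ol{X_J}\\X_J&1+X_J'\end{pmatrix}+R_J
\end{equation}
with $\|R_J\|\le CB^{-6/5}$ and $\|\partial_hR_J\|\le CB^{-6/5}Y(h1_J)$.
\end{lemma}

\begin{proof}
By homogeneity, let $Y(h1_{J'})\le1$. Apply Lemma \ref{sew} to $U_n+\mathsf t\,\partial_hU_n$, in the algebra of matrix polynomials in $\mathsf t$ modulo $\mathsf t^2$. The product is $A_I+\mathsf t\,\partial_hA_I$ at $\lambda=0$. We have $\mathcal N(I)\le C(1+Y)w_I$, and hence $V(J')\le C(1+Y)^3w_{J'}^3$.

Take the largest $M'\le M$ for which this bound is below a small constant. If there is none, take $M'=1$, for which the assertions are trivial. This proves the lemma at $\lambda=0$. Since all partial products are bounded, changing each factor by $O(1/(BM))$ changes them by $O(1/B)$.
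\end{proof}

\begin{lemma}\label{der}
Let $\lambda=i\eta$ with $\eta\asymp\eps^2/B$. If $n\le N$ is a multiple of $M$, then
\[
|\partial_h\log P_n|+|\partial_hr_n|\le CB^6(1+Y)^5\,Y(h).
\]
Moreover, the first derivatives of $\log P_n$ and $r_n$ with respect to the $\phi_j$ and $\eps$ are always $O(k^{10})$.
\end{lemma}

\begin{proof}
Let $J'$ be as in Lemma \ref{win}. Start at its left end with a vector $(r,1)^T$, $|r|\le1$, and let $(c_1,c_2)^T$ be its image. We first show that $\tilde r=c_1/c_2$ satisfies $1-|\tilde r|\ge c\eta M'$.

The form $|c_2|^2-|c_1|^2$ is multiplied by $1-\eps^2$ under $1+U_j$. It increases by $(1-e^{-2\eta})|c_1|^2$ under the diagonal factor. If $|r|\le1/2$, it starts above $3/4$. Otherwise $|c_1|\ge1/4$ throughout $J'$. In both cases it ends above $c\eta M'$, while $1/2\le|c_2|\le2$.

Now fix $|r'|\le1$ and differentiate $\log(P_n(1+r'r_n))$. By the invariance of the cone, the contribution of $J'$ has the form
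\[
\frac{(r'',1)\,\partial_hA_{J'}\,(r,1)^T}{c_2(1+r''\tilde r)},\qquad|r''|\le1 .
\]
It is thus at most $CY(h)/(\eta M')$. There are at most $N/M'$ contributions, and $N/(\eta M'^2)\le CB^6(1+Y)^5$. The choices $r'=0$ and $r'=1/2$ give the first assertion. The same computation with single sites gives the bound $CN/\eta\le Ck^{10}$.
\end{proof}

\section{Equidistribution of the Phases}\label{s4}

From here to the end of Subsection \ref{s72}, $a$ is a Gaussian modulation, $\alpha\in{\rm DC}(2/d)$, and $d$ exceeds a sufficiently large absolute constant.

\subsection{Gaussian Modulations}

Let $g$ be a centered stationary Gaussian field with covariance coefficients $\kappa_m$, and suppose $s^2\kappa_m\le\tau_m^2/2$. Then we can write
\begin{equation}\label{split}
a=a'+sg,
\end{equation}
where $a'$ is independent of $g$ and is a Gaussian modulation with $\tau/2$ in place of $\tau$. The Lipschitz norms of $a$ and $a'$ exceed a large $k$ with probability at most $e^{-ck^2}$. We discard these events without further comment.

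We shall use the kernel $K(y)=\prod_{j=1}^d\cos^{2\Lambda}(\pi y_j)\in\mathcal T_\Lambda$ and write $K_{nn'}=K((n-n')\alpha)$. It satisfies
\begin{equation}\label{K}
K(0)=1,\quad K(y)\le e^{-c\Lambda\|y\|^2},\quad0<\hat K(m)\le\Lambda^{-d/2}\quad(|m|\le\Lambda).
\end{equation}
For $\alpha\in{\rm DC}(\xi)$, the integers $j$ with $\|j\alpha\|\le r$ are at mutual distance at least $cr^{-1/\xi}$. Therefore
\begin{equation}\label{count}
\#\{0<|j|\le n:\|j\alpha\|\le r\}\le Cnr^{1/\xi},\qquad\sum_{0<|j|\le n}K(j\alpha)\le Cn\Lambda^{-1/(3\xi)} .
\end{equation}
The second bound follows from the first with $r=\Lambda^{-1/3}$.

\begin{definition}
A modulation is \emph{$k$-uniform} if
\[
\Bigl|\int u(\theta)\prod_{0\le n<k^5}z_n^{\beta_n}\Bigr|\le k^{-d/4}\|u\|_\infty
\]
for all $u\in\mathcal T_{k^{1/20}}$ and all integer vectors $\beta$ with $0<\sum|\beta_n|\le800$.
\end{definition}

\begin{lemma}\label{unif}
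Fix a large $k$. With probability at least $1-k^{-d/5}$, the modulation $a+h/2k$ is $k$-uniform for every real $h\in\mathcal T_{k^{1/100}}$ with $\|h\|_\infty\le k^{1/100}$.
\end{lemma}

\begin{proof}
Fix $\beta$ and put $\hat\beta(m)=\sum_n\beta_n\be(nm\cdot\alpha)$. The points $n\alpha$ with $\beta_n\neq0$ are $ck^{-10/d}$-separated. Choose one of them, $n_0\alpha$. For each other point take an affine function of one variable $\be(y_j)$ which vanishes there and equals $1$ at $n_0\alpha$, with $j$ a coordinate realizing the distance. The product of these functions is $\sum_{m\in[0,800]^d}p_m\be(m\cdot y)$, with $\sum|p_m|\le Ck^{8000/d}$. For every $m_0$ we get
\[
\Bigl|\sum_mp_m\hat\beta(m_0+m)\Bigr|=|\beta_{n_0}|\ge1 .
\]
So every translate of $[0,800]^d$ contains a point $m$ with $|\hat\beta(m)|\ge ck^{-8000/d}$. Translating by $1600d$ times the coordinate vectors, we obtain $d$ such points $m^{(1)},\dots,m^{(d)}$. They are linearly independent by diagonal dominance.

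Let $\Phi(\theta)=\sum\beta_na(\theta_n)$. By \eqref{gauss},
\[
{\rm Var}\bigl(\Phi(\theta)-\Phi(\theta')\bigr)\ge ck^{-16000/d}\sum_j\|m^{(j)}\cdot(\theta-\theta')\|^2 .
\]
The map $y\mapsto(m^{(j)}\cdot y)_j$ preserves Haar measure. Hence $I_{\beta,m}=\int\be(m\cdot\theta)e^{2ik\Phi}$ satisfies
\[
\E|I_{\beta,m}|^2\le\iint e^{-2k^2{\rm Var}(\Phi(\theta)-\Phi(\theta'))}\rd\theta\,\rd\theta'\le Ck^{-d+8000}.
\]
Sum over the $O(k^{4000})$ vectors $\beta$ and over $|m|\le k^{1/10}$. By Markov's inequality, $\sum|I_{\beta,m}|^2\le k^{-3d/5}$ with probability at least $1-k^{-d/5}$. In that case $|\int ue^{2ik\Phi}|\le k^{-3d/10}\|u\|_2$ for all $u\in\mathcal T_{k^{1/10}}$.

Adding $h/2k$ to $a$ multiplies the integrand by $\exp(i\sum\beta_nh(\theta_n))$. Up to an error smaller than any power of $k$, this factor equals its Taylor polynomial of order $k^{1/50}$, which lies in $\mathcal T_{k^{3/100}}$. The lemma follows.
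\end{proof}

\subsection{Moments}

In the \emph{independent model}, the $z_n$ are independent of each other and of $\theta$, and uniform on the circle. For polynomials of bounded degree in this model, all $L^p$ norms with $2\le p<\infty$ are comparable, by hypercontractivity \cite{We}.

Suppose that the modulation is $k$-uniform. Consider a polynomial of degree at most $800$ in the $z_n^{\pm1}$, $0\le n<N$, whose coefficients lie in $\mathcal T_{k^{1/20}}$ and are $O(k^C)$. Its integral over $\theta$ differs from its mean in the independent model by at most $k^{-d/8}$. We call this the \emph{comparison principle}, and we fix $p=200$.

\begin{lemma}\label{mom}
Let the modulation be $k$-uniform. Then
\begin{equation}\label{momeq}
\int[u]^p\le C\kappa^pB^{-16}+k^{-p}
\end{equation}
in each of the following cases, for every fixed choice of the signs:
\begin{itemize}
\item[i):] $u_n=\eps h(\theta_n)z_n^{\pm1}$, where $h\in\mathcal T_{k^{1/100}}$ and $\|h\|_\infty\le1$, with $\kappa=\|h\|_p$;
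\item[ii):] $u_n=\eps^2z_n^{\pm1}\sum_{n'\in[0,N)\setminus\{n\}}c_{nn'}z_{n'}^{\pm1}$, where the constants satisfy $|c_{nn'}|\le K_{nn'}$, with $\kappa=B^{3/2}\Lambda^{-d/12}$;
\item[iii):] $u_n=\eps^2c_nz_n^{\pm2}$, where $|c_n|\le1$, with $\kappa=\eps$.
\end{itemize}
In particular, $\int Y^p\le CB^{-16}$.
\end{lemma}

\begin{proof}
It suffices to show that in the independent model the two sums in \eqref{semi} have $L^p$ norms at most
\begin{equation}\label{crit}
C\kappa(\eps^2|I|)^{1/2}\quad\text{and}\quad C\kappa\,\eps^2|I| .
\end{equation}
Indeed, the comparison principle then gives
\[
\int[u]^p\le C\kappa^p\sum_I(\eps^2|I|)^{p/10}+k^{-p},
\]
and the sum is at most $CB^4\ell^{20}$.

By hypercontractivity we need only compute $L^2$ norms for fixed $\theta$. In cases i) and iii) the monomials are distinct, which gives \eqref{crit}. In case i) one also uses $\int(|I|^{-1}\sum_I|h_n|^2)^{p/2}\le\|h\|_p^p$.

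In case ii) each monomial occurs at most six times, apart from the exception below. By \eqref{count}, the squared norms are then at most $C\eps^4|I|N\Lambda^{-d/6}$ and $C\eps^6|I|^2N\Lambda^{-d/6}$, and $N\eps^2\le B^3$. The exception arises in the second sum, when $z_{n'}^{\pm1}$ cancels against the additional factor. This leaves $z_n^{\pm1}$ with a coefficient at most $C\eps^3|I|\Lambda^{-d/6}$. These terms also satisfy \eqref{crit}, because $\eps^2|I|\le1$.
\end{proof}

\section{Complex Spectral Parameter}\label{s5}

By a \emph{net} we mean a set of values of $k$ with local spacing comparable to $k^{-50}$. Probabilities of size $O(k^{-d/6})$ are summable over a net.

\begin{lemma}\label{cplx}
Almost surely, for every large $k$ there is $\eta\in[k^{-5},\eps^2(\log k)^{-4}]$ with
\[
|\gamma(i\eta)|+|\gamma(2i\eta)|\le C\eps^2(\log k)^{-4}.
\]
\end{lemma}

\begin{proof}
Fix a large $k$. Take $B\asymp(\log k)^{20}$ and $\Lambda=\lfloor(\log k)/2\sigma\rfloor$. Let $\lambda=i\eta$, where $\eta=\eps^2/B$ or $2\eps^2/B$, and put $F=\int\log|P_N|$.

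The lower right entry of a product of two consecutive blocks is the product of their lower right entries times $1+r'r$, with $|r'r|\le e^{-\eta}$. By stationarity and \eqref{P},
\begin{equation}\label{add}
|\gamma(i\eta)-F/N|\le C(\log k)/N .
\end{equation}

Use \eqref{split} with $s=B^2/2k$ and with $g$ of covariance $K$. Thus $g$ adds $B^2g(\theta_n)$ to $\phi_n$. Fix $a'$ satisfying the conclusion of Lemma \ref{unif}, and let $\E$ refer to $g$. On the convex set $\mathcal C=\{B^2\|g\|_\infty\le k^{1/100}\}$ the modulation $a$ is $k$-uniform. The complement of $\mathcal C$ has probability smaller than any power of $k$. All quantities below are $O(k^C(1+\|g\|_\infty))$, so the complement does not affect the estimates.

\claim1 $|\E F|\le CB^{4-6/5}$.

For a window $J$, let $r_J$ be the value of $r_n$ at its left end. Then $\log|P_N|=\sum_JF_J$, where $F_J=\log|(0,1)A_J(r_J,1)^T|$. If $Y\le1$, then $\lambda$ changes $A_J$ by $O(B^{-2})$, and \eqref{exp} gives
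\begin{equation}\label{FJ}
F_J=\re\bigl(X_J'+X_Jr_J-\tfrac12X_J^2r_J^2\bigr)+O(B^{-6/5}).
\end{equation}
If $Y>1$, all terms are $O(Y^{5/2})$ by Lemma \ref{win}. So the error in \eqref{FJ} has integral $O(B^{-6/5})$ by Lemma \ref{mom}. The integral of $X_J'$ is negligible by the comparison principle.

Gaussian integration by parts gives $\E[g(\theta_n)\Psi]=B^2\sum_{n'}K_{nn'}\E[\partial\Psi/\partial\phi_{n'}]$ for smooth functions $\Psi$ of the phases. Take $\Psi=\eps z_n\varphi$ and sum over $n\in J$. We obtain
\begin{equation}\label{ward}
i\,\E[X_J\varphi]=-\E[\partial_h\varphi]+B^{-2}\,\E\Bigl[\varphi\,\eps\sum_{n\in J}g(\theta_n)z_n\Bigr],\qquad h_{n'}=\eps\sum_{n\in J}K_{nn'}z_n .
\end{equation}
Apply this to $\varphi=r_J$ and to $\varphi=X_Jr_J^2$, and integrate over $\theta$. The last term is $O(B^{-2})$, by the Cauchy--Schwarz inequality, the comparison principle and $\E\|g\|_2^2=1$.

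The function $r_J$ depends only on the sites to the left of $J$. On these sites, $\eps hz$ and $\eps h\bar z$ are of type ii) in Lemma \ref{mom}. Also $|\partial_hX_J|\le[\eps hz]$, and $\eps hz$ is a sum of sequences of types ii) and iii). As $d$ is large, all these seminorms have $L^p$ norm at most $B^{-10}$. Lemma \ref{der} and H\"older's inequality give $\int|\partial_h\varphi|\le CB^{-4}$.

Hence $|\E\int F_J|\le CB^{-6/5}$, and the claim follows by summing over the windows.

\claim2 $|F-\E F|\le B$ outside a set of probability smaller than any power of $k$.

Let $h$ be a unit vector of the Cameron--Martin space of $g$, that is, $\sum|\hat h(m)|^2/\hat K(m)=1$. By \eqref{K}, $\|h\|_\infty\le1$ and $\|h\|_2^2\le\Lambda^{-d/2}$. Thus $\|h\|_p\le\Lambda^{-d/2p}$. By Lemma \ref{der} and Lemma \ref{mom} i), the derivative of $F$ along $h$ at a point of $\mathcal C$ is at most
\[
B^2\int|\partial_h\log P_N|\le CB^8\bigl(\Lambda^{-d/2p}+k^{-1}\bigr)\le1 .
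\]
So $F$ is $1$-Lipschitz on $\mathcal C$. Also $|F|\le N$ everywhere. Extend $F|_{\mathcal C}$ to a function with both properties. Gaussian concentration for the extension proves the claim.

\medskip
Thus $|F|/N\le C\eps^2B^{-1/5}$ with probability at least $1-Ck^{-d/5}$. By the Borel--Cantelli lemma, this almost surely holds at all large points of a net. Passing to a nearby $k$, with $N$ and $\eta$ kept fixed, changes $F$ by $o(1)$, by the last part of Lemma \ref{der}. Now \eqref{add} completes the proof.
\end{proof}

\section{Regularity of the Rotation Number}\label{s6}

\subsection{Intermediate Scales}

On the scales considered first, the available variations of $a$ oscillate too slowly to move the scatterers individually. We construct variations which nevertheless act like a shift of $\lambda$ on a prescribed part of the line.

\begin{lemma}\label{mid}
Almost surely, for all large $k$ and all powers of two $\Lambda$ with $(\log k)^2\le\Lambda\le k^{1/300}$,
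\[
D(e^{-3\sigma\Lambda})\le C\eps^2\Lambda^{-2}.
\]
\end{lemma}

\begin{proof}
Fix $\Lambda$ and a point $k_0$ of a net, and consider $|k-k_0|\le Ck_0^{-50}$. Put $\delta=e^{-3\sigma\Lambda}$ and $B=\Lambda^2$, and define the scales \eqref{scales} at $k_0$. Group the windows into $B^2$ consecutive \emph{boxes} $\mathcal B_j$ of $B^2$ windows each.

Use \eqref{split} with $s=\frac\tau2e^{-\sigma\Lambda}$ and with $g$ the standard Gaussian vector of the real space $\mathcal T_\Lambda\subset L^2$. Fix a $k_0$-uniform $a'$. In Claim 1, and in the definition of $Y$, everything refers to $a'$, $k_0$ and $\lambda=0$.

\claim1 there is $\mathcal G\subset\T^d$, with complement of measure $O(B^{-12})$, such that the following holds for $\theta\in\mathcal G$. We have $Y\le1$, and there are real $h^j\in\mathcal T_\Lambda$ with $\|h^j\|_\infty\le k_0^4$ such that
\begin{equation}\label{ctrl}
\partial_{h^j}G_J(\vartheta)=1_{\{J\subset\mathcal B_j\}}+O(B^{-1/5})
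\end{equation}
for all $j$, all windows $J$ and all $\vartheta$.

Fix a window $J$ and cut it into $B$ blocks $b$ of equal length. For each block $b=[n_0,n_1)$ other than the first and the last, let $\psi_b$ equal $1$ on $[n_0,n_1]$ and decrease linearly to $0$ across the two adjacent blocks. Put
\[
W_n=\sum_bX_b\psi_b(n),\qquad\dot W_n=W_{n+1}-W_n,
\]
\[
h(y)=\frac2\eps\re\sum_n\dot W_n\bar z_nK(\theta_n-y).
\]
Then $W$ vanishes at both ends of $J$ and outside $J$. Moreover, $\eps h_nz_n=\dot W_n+u_n$, where
\[
u_n=\ol{\dot W_n}z_n^2+z_n\sum_{n'\ne n}K_{nn'}\bigl(\dot W_{n'}\bar z_{n'}+\ol{\dot W_{n'}}z_{n'}\bigr).
\]
We need three estimates.

First, the increments of $\psi_b$ are at most $2B^2\eps^2$. So $u$ is a sum of $O(B)$ sequences of types ii) and iii), each multiplied by $2B^2X_b$ or $2B^2\ol{X_b}$. For these sequences $\kappa\le B^{-100}$. By Lemma \ref{mom} and Markov's inequality, $Y\le1$ and $[u]\le B^{-10}$ outside a set of measure $O(B^{-16})$.

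Second, $\dot W$ satisfies \eqref{crit} with $\kappa=1$. Its first sum is an increment of $W$, which has $L^2$ norm $O(\eps|I|^{1/2})$. Its second sum has the form $\pm\eps\sum_{n'}z_{n'}^{\pm1}(W_{n''}-W_{n_*})$, where $n''\in\{n',n'+1\}$ and $n_*$ is an endpoint of $I$. The part with $n'\in I\cap b$ consists of $O(1)$ products of two linear forms in the $z_n^{\pm1}$, each of norm $O(\eps|I\cap b|^{1/2})$. Summing over $b$ gives $O(\eps^2|I|)$. So \eqref{momeq} applies, and $[\dot W]\le1$ outside a set of measure $O(B^{-16})$.

Third, consider $Z=\eps\sum z_n\ol{W_n}$ and $Z'=\eps\sum z_n\ol{W_{n+1}}$. In the independent model both have mean $\ell(1-2/B)$. Their standard deviation is $O(\ell B^{-1/2})$, since they only couple equal or adjacent blocks. By $p$th moments and the comparison principle, both are $\ell+O(B^{-6/5})$ outside a set of measure $O(B^{-16})$.

Let $\mathcal G$ be the set where these estimates hold for all $B^4$ windows. On $\mathcal G$,
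\[
\partial_hX_J=O(B^{-10}),\qquad\partial_hX_J'=-i(Z+\ol{Z'})+O(B^{-10})=-2i\ell+O(B^{-6/5}).
\]
By \eqref{exp}, $\partial_hA_J=2i\ell\,{\rm diag}(1,-1)+O(B^{-6/5})$. Since $A_J=1+O(B^{-2/5})$, this yields $\partial_hG_J=4\ell+O(B^{-6/5})$. On any other window $J'$ we have $\eps hz=u$, so $\partial_hG_{J'}=O(B^{-10})$ by Lemma \ref{win}.

Let $h^j$ be the sum of the functions $h/4\ell$ over the windows of $\mathcal B_j$. Then \eqref{ctrl} holds. Finally, $|h|\le CB/\eps$ gives $\|h^j\|_\infty\le k_0^4$.

\medskip
We now pass to $a$ and $k$. The ball $\mathcal C=\{\|g\|_2\le e^{\sigma\Lambda/2}\}$ has probability at least $1-e^{-\sigma\Lambda/2}$. For $g\in\mathcal C$ and $|\lambda|\le2\delta$, each $A_n$ changes by $O(k^{-40})$. The partial products in a window stay bounded when $\theta\in\mathcal G$, so $\partial_{h^j}A_J$ changes by $O(M^2k^{-36})$. Thus \eqref{ctrl} remains true, and $\partial_\lambda G_J=O(M)$. In what follows we use the boundary phases $0$ in the frame \eqref{stat}.

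\claim2 for $\theta\in\mathcal G$, the probability that $g\in\mathcal C$ and that two boxes are $\delta$-resonant for one and the same $k$ is at most $e^{-\sigma\Lambda/2}$.

First fix $k$, two boxes $\mathcal B_j,\mathcal B_{j'}$, and a label for each. Let $\mathcal S$ be the set of $g\in\mathcal C$ for which both labelled eigenvalues lie in $[-2\delta,2\delta]$. Suppose that $g,g'\in\mathcal S$ and
\[
2ks(g-g')=th^j+t'h^{j'},\qquad\text{say with }t\ge|t'| .
\]
Evaluate the window maps of $\mathcal B_j$ for $g$ and for $g'$, each at its own eigenvalue. By \eqref{ctrl}, the former exceed the latter everywhere by at least $t/2-CM\delta$. The labels agree, so monotonicity forces $t\le CM\delta$.

The functions $h^j,h^{j'}$ are linearly independent by \eqref{ctrl}. Every slice of $\mathcal S$ parallel to their span has diameter at most $k^C\delta/s$. Hence $\mathcal S$ has probability at most $k^C\delta^2/s^2$.

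There are at most $k^C$ choices of boxes and labels. Changing $k$ by $c\delta/k$ moves the eigenvalues by at most $\delta$, so $Ck/\delta$ values of $k$ suffice. The total probability is at most $k^C\delta/s^2\le e^{-\sigma\Lambda/2}$.

\medskip
By Fubini's theorem and Markov's inequality, with probability at least $1-2e^{-\sigma\Lambda/4}$ we have $g\in\mathcal C$, and the set $\mathcal E\subset\mathcal G$ of phases $\theta$ with a double resonance has measure at most $e^{-\sigma\Lambda/4}\le1/N$.

Each interval $J'$ of Lemma \ref{win} has $n_{J'}(\delta)=O(1)$, because its partial products stay near the identity. On $\mathcal G\setminus\mathcal E$ at most one box is resonant, and so $n_{[0,N)}(\delta)\le CB^2$. On $\mathcal E$ we use the bound $N$. Off $\mathcal G$ we use the bound $CB^4(1+Y)^{5/2}$, whose integral there is $O(1)$ by the Cauchy--Schwarz inequality. Now \eqref{dos} gives $D(\delta)\le CB^2/N\le C\eps^2/B$.

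The exceptional probabilities, including that of Lemma \ref{unif}, are summable over $k_0$ and $\Lambda$.
\end{proof}

\subsection{Small Scales}

From now on $N$ is a free parameter, and $\delta_N=\exp(-N^{7/d})$. At an endpoint $n$ we use the boundary phase $-2ka(\theta_n)$ in the frame \eqref{stat}. Intervals $[n_0,n_1)$ are called \emph{separated} if the corresponding sets $[n_0,n_1]$ are disjoint.

\begin{lemma}\label{deep}
Almost surely the following statements hold.
\begin{itemize}
\item[i):] For all large $N$, all $k\in[k_1,N]$, all $\theta$ and all $|I|\ge N$, we have $n_I(\delta_N)\le C|I|N^{-1/2}$.
\item[ii):] For almost every $\theta$, all large $N$ and all $k\in[k_1,N]$, no two separated intervals in $[-N,N]$ are both $\delta_N$-resonant.
\end{itemize}
\end{lemma}

\begin{proof}
Take $\Lambda=\lceil N^{5/d}\rceil$. By \eqref{K}, $K_{nn'}\le\exp(-cN^{1/d})$ for distinct $n,n'\in[-N,N]$. So the matrix $(K_{nn'})$ is at least $1/2$. By \eqref{gauss}, the covariance matrix of $(a(\theta_n))_{|n|\le N}$ is then at least $s^2$, where $s=\exp(-N^{6/d})$. For fixed $\theta$ we can thus write $a(\theta_n)=a_n'+s\xi_n$, with standard Gaussians $\xi_n$ that are independent of each other and of the $a_n'$.

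In the variable $\vartheta+2ka(\theta_n)$, the boundary phases are $0$. The $n$th step is a map independent of $a$, followed by the translation by
\[
\omega+\lambda+2k\bigl(a(\theta_{n+1})-a(\theta_n)\bigr).
\]
Given the $a_n'$, separated intervals are therefore independent. Adding $t(n-n_0)$ to the $\xi_n$ on $[n_0,n_1]$ shifts all eigenvalues of $[n_0,n_1)$ by $-2kst$. Integration along this direction shows that an interval is $2\delta_N$-resonant with probability at most $CN^3\delta_N/s$. Hence, for fixed $(\theta,k)$, the probability that some $j$ separated intervals in $[-N,N]$ are all $2\delta_N$-resonant is at most $\delta_N^{j-o(1)}$.

Changing $(\theta,k)$ by $\delta_NN^{-3}$ moves the eigenvalues by at most $\delta_N$. A grid in $k$ of this spacing has $\delta_N^{-1-o(1)}$ points. Taking $j=2$, we get ii) from the Borel--Cantelli lemma and Fubini's theorem.

A grid in $(\theta,k)$ has $\delta_N^{-d-1-o(1)}$ points. Taking $j=d+2$, we find that for all large $N$, all $k\le N$ and all $\theta$, no stretch of length $N$ contains $d+2$ separated $\delta_N$-resonant intervals. Cut $I$ into pieces of length about $\sqrt N$. Each stretch contains at most $2d+2$ resonant pieces, and each of these has $O(\sqrt N)$ eigenvalues. Additivity gives i).
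\end{proof}

\section{Lyapunov Exponent and Localization}\label{s7}

\subsection{Positivity}

We can now prove the main result.

\begin{theorem}\label{main}
There is an absolute constant $d_0$ with the following property. Let $d\ge d_0$ and $\alpha\in{\rm DC}(2/d)$, and let $a$ be a Gaussian modulation. For almost every $a$ with $\|a\|_\infty<1/4$,
\[
L(k^2)=\tfrac12\eps(k)^2\bigl(1+O((\log k)^{-2})\bigr)\qquad\text{as }k\to\infty .
\]
In particular, there is $E_0$ such that $L(E)>0$ for all $E\ge E_0$. Moreover, $L(E)\sim v^2/8E$ if $v\ne0$, and $L(E)\sim\jmath^2/32E^2$ if $v=0$.
\end{theorem}

\begin{proof}
Let $k$ be large. Lemma \ref{deep} i) gives $D(t)\le C|\log t|^{-d/14}$ when $|\log t|\ge k^{1/400}$. As $d$ is large, this is at most $\eps^2|\log t|^{-2}$. Together with Lemma \ref{mid}, we obtain
\[
D(t)\le C\eps^2|\log t|^{-2}\qquad\text{for }0<t\le t_0:=e^{-6\sigma(\log k)^2}.
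\]
Take $\eta$ from Lemma \ref{cplx}, so that $\Delta\le C\eps^2(\log k)^{-4}$ in Lemma \ref{lthou}. Then
\[
|\gamma(0)|\le C\Delta+C\Delta\log\frac\eta{t_0}+C\eps^2\int_0^{t_0}\frac{\rd t}{t\log^2t}\le C\eps^2(\log k)^{-2}.
\]
Now apply \eqref{L} and \eqref{eps}.
\end{proof}

\subsection{Localization}\label{s72}

\begin{theorem}\label{loc}
In the setting of Theorem \ref{main}, for almost every $a$ with $\|a\|_\infty<1/4$ there is $E_0$ with the following property. For almost every $\theta$, the spectrum of $H_\theta$ in $[E_0,\infty)$ is pure point, and every eigenfunction with energy $E\ge E_0$ satisfies
\[
\limsup_{|x|\to\infty}|x|^{-1}\log|\psi(x)|\le-L(E)<0 .
\]
\end{theorem}

\begin{proof}
Take $E_0\ge k_1^2$ as in Theorem \ref{main} and $\theta$ as in Lemma \ref{deep} ii). By the eigenfunction expansion, spectrally almost every energy has a polynomially bounded solution; see \cite{BR} for measure potentials. So let $k^2\ge E_0$, and let $c(n)$ be a nonzero polynomially bounded solution of \eqref{rec}. It suffices to show that it decays at the rate $L=L(k^2)$.

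\claim1 if $I$ is not $\delta_N$-resonant for some $N\le|I|^{10}$, then $|I|^{-1}\log|f_I(0)|\ge\gamma(0)-o(1)$ as $|I|\to\infty$.

Use \eqref{f} and \eqref{thou}, and fix a small $t_*>0$. The contribution of the $|t_j|>t_*$ converges to the corresponding integral against $\nu$. By Lemma \ref{deep} i), $n_I(t)\le C|I||\log t|^{-2}$ for $\delta_{|I|}\le t\le t_*$. So the $t_j$ in this range contribute $O(1/|\log t_*|)$. The remaining $t_j$ number $O(|I|^{1/2})$, and each has $|\log|t_j||\le|I|^{70/d}$. They contribute $o(1)$. Let $t_*\to0$.

\medskip
By unique ergodicity, the products of the matrices in \eqref{rec} over intervals of length $m$ have norm at most $e^{(L+o(1))m}$, uniformly in $\theta$ \cite{Fu}. The same holds for their inverses.

Let $I=[n-m,n+m)$ be as in the claim. Let $c^\pm$ be the solutions of \eqref{rec} with the prescribed boundary values at $n\pm m$. Wronskians have constant modulus, and $|\det(c^-,c^+)|\ge e^{(L-o(1))2m}$. Hence the identity
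\[
\det(c^-,c^+)\,c=\det(c,c^+)\,c^-+\det(c^-,c)\,c^+
\]
gives
\begin{equation}\label{poisson}
\|c(n)\|\le e^{-(L-o(1))m}\bigl(\|c(n-m)\|+\|c(n+m)\|\bigr).
\end{equation}

For large $|n|$ take $m=\lfloor|n|^{1/2}\rfloor$ and $N=m^3$. Since $c(0)\ne0$, \eqref{poisson} forces $[-m,m)$ to be $\delta_N$-resonant. By Lemma \ref{deep} ii), the interval with center $n$ and half-length $|n|-m-1$ is not. Applying \eqref{poisson} to it gives $\|c(n)\|\le e^{-(L-o(1))|n|}$.
\end{proof}

\subsection{Few Frequencies}

Fourth moments suffice for a statement in the mean. The arithmetic condition in the next theorem holds for almost every $\alpha$ if $d\ge3$, and for no $\alpha$ if $d\le2$.

\begin{theorem}\label{three}
Let $q=0$, $v\neq0$ and $\alpha\in{\rm DC}(2/5)$, and let $a$ be a Gaussian modulation. On the event $\|a\|_\infty<1/4$,
\[
\frac1R\int_R^{2R}\Bigl|\frac{8k^2}{v^2}L(k^2)-1\Bigr|\,\rd k\to0\qquad\text{in probability as }R\to\infty .
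\]
\end{theorem}

\begin{proof}
Fix $T\ge1$ and take a power of two $N$ with $T/2<N\eps^2\le T$. Let $\lambda=0$ and $k\to\infty$. In Claims 1 and 2 the estimates are uniform in $\theta$, and constants may depend on $T$.

\claim1 for $I\subset[0,N)$, the sum of $|\E z_{n_1}z_{n_2}\bar z_{n_3}\bar z_{n_4}|$ over the quadruples in $I^4$ with nonconstant monomial is $o(|I|^2)$, uniformly in $I$.

Let $\beta\ne0$ be the exponent vector of the monomial. The expectation is at most $\exp(-ck^{0.02})$ unless $|\hat\beta(m)|\le k^{-0.99}$ for all $|m|\le2$, so assume the latter.

In each coordinate, the first two power sums of the pair $\be(n_1\alpha_j),\be(n_2\alpha_j)$ are then close to those of the other pair. Hence so are the products, and $\|(n_1+n_2-n_3-n_4)\alpha\|\le Ck^{-0.99}$. The condition on $\alpha$ forces $n_1+n_2=n_3+n_4$. With $l=n_3-n_1\ne0$ and $l'=n_4-n_1\ne0$, we get
\[
|\hat\beta(m)|=|1-\be(lm\cdot\alpha)|\,|1-\be(l'm\cdot\alpha)| .
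\]
Taking for $m$ a suitable coordinate vector, or a sum of two, gives $\|l\alpha\|\|l'\alpha\|\le Ck^{-0.99}$. By \eqref{count} and a dyadic decomposition, there are $O(|I|^3k^{-2.4})=o(|I|^2)$ such quadruples.

\claim2 $\E\log_+\|A_{[0,N)}\|$ differs by $o(1)$ from its value in the independent model.

We may assume that $N\eps^2$ converges. Claim 1 gives $\E\mathcal N(I)^4\le C(\eps^2|I|)^2$, so $V=V([0,N))$ is bounded in $L^{4/3}$. The maximal dyadic intervals with $V(I)\le c_0$ partition $[0,N)$. Their number is $O(1+V)$, because $\sum_IV(I)\le CV$. By Lemma \ref{sew}, $\log\|A_I\|\le C(1+V)$ for all $I\subset[0,N)$. This gives tightness of the partial products and uniform integrability.

Fix a power of two $B$. Cut $[0,N)$ into $B$ equal intervals $J$, and each $J$ into $B$ equal blocks $b$. Let $\tilde A_J$ be $1+S_1(J)+S_2(J)$ with the pairs from a common block deleted. This is a polynomial in the $X_b$ and their conjugates. We have $\E V(J)\le CB^{-3/2}$, and the deleted terms have $L^2$ norm at most $CB^{-3/2}+o(1)$. Thus $\sum_J\|A_J-\tilde A_J\|\to0$ in probability, as $k\to\infty$ and then $B\to\infty$. By tightness, so does $A_{[0,N)}-\prod\tilde A_J$.

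All this also holds in the independent model. It remains to show that the $X_b$ converge in law to independent complex Gaussians of variance $\lim\eps^2|b|$.

Use \eqref{ward} with $b$ in place of $J$, with a fixed $\Lambda$, and with a fixed amplitude $S$ in place of $B^2$. Let $\varphi$ be a bounded function of the block sums with bounded derivatives. The last term of \eqref{ward} is $O(1/S)$, since given $g$ the variables $z_n$ are orthogonal up to $\exp(-ck^{0.02})$. By Claim 1 and \eqref{count}, the $L^2$ norms of
\[
\partial_hX_{b'}\qquad\text{and}\qquad\partial_h\ol{X_{b'}}+i\eps^2|b|\,1_{\{b=b'\}}
\]
are $O(\Lambda^{-5/12})+o(1)$. Let $k\to\infty$ and then $S,\Lambda\to\infty$. Every limit law satisfies
\[
\E[X_b\varphi]=(\lim\eps^2|b|)\,\E\bigl[\partial\varphi/\partial\ol{X_b}\bigr].
\]
Applied to characters, this identity determines the characteristic function and shows that the law is the required Gaussian.

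\medskip
In the independent model, $\log|P_N|$ is a martingale with increments $O(\eps)$, by \eqref{P}. So $\E\log_+\|A_{[0,N)}\|\le C\sqrt T$ there, with $C$ independent of $T$. Since $\gamma(0)\le N^{-1}\int\log\|A_{[0,N)}\|$ and $T$ is arbitrary, Claim 2 gives $\E\gamma(0)_+=o(\eps^2)$. With $Z(k)=8k^2L(k^2)/v^2-1$, it follows that $\E[Z(k)_+;\|a\|_\infty<1/4]\to0$. Because $|Z|=2Z_+-Z$, the next claim completes the proof.

\claim3 if $\|a\|_\infty<1/4$ and $0\le\chi\in C_c^\infty(0,\infty)$, then
\[
R^{-1}\int\chi(k/R)Z(k)\,\rd k\ge-o(1).
\]

Let $\zeta=k+iy$ and $u(\zeta)=L(\zeta^2)$. For $k>0$ this function is upper semicontinuous in $y\ge0$ and harmonic in $y>0$. Put $\beta=v/(2i\zeta)$. A scatterer followed by a gap multiplies $c_2$ by $(1-\beta-\beta r)e^{-i\zeta(x_{n+1}-x_n)}$, and it maps $r=c_1/c_2$ to
\[
e^{2i\zeta(x_{n+1}-x_n)}\,\frac{(1+\beta)r+\beta}{1-\beta-\beta r}.
\]
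For $y\ge C/k$ the unit disk is invariant, which gives $u=y+O(1/k)$. For smaller $y$ the same estimate is trivial. For $y=1,2$ the invariant section is $r=\beta\sum_{j\ge1}e^{2i\zeta(x_0-x_{-j})}+O(k^{-2})$, whence
\[
u-y=\frac{v^2}{8k^2}+\frac{vy}{2k^2}-\re\Bigl(\beta^2\sum_{j\ge1}\int e^{2i\zeta(x_0-x_{-j})}\Bigr)+O(k^{-3}).
\]
Let $\Phi(y)=R^{-1}\int k^2\chi(k/R)(u-y)\,\rd k$. Harmonicity and two integrations by parts give $\Phi''=O(1/R)$ on $(0,2]$. By semicontinuity, $\Phi(0)\ge2\Phi(1)-\Phi(2)-O(1/R)$. The terms linear in $y$ cancel in this combination. The oscillating terms contribute $o(1)$, since $x_0-x_{-j}\ge j/2$. Therefore $\Phi(0)\ge\frac{v^2}8\int\chi(t)\,\rd t-o(1)$, which is the claim.
\end{proof}

With a single frequency, the conclusion of Theorem \ref{main} fails on the whole high-energy spectrum.

\begin{theorem}\label{one}
Let $d=1$, let $\alpha$ be irrational, and let $a$ be real analytic with $\|a\|_\infty<1/4$. Then $L(E)=0$ for all sufficiently large $E$ in the spectrum of $H_\theta$.
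\end{theorem}

\begin{proof}
Normalize $\mathsf A_0$ to have determinant one, and let $\mathcal L(y)$ be the exponent of its analytic continuation to $\theta+iy$. This is an even, convex, nonnegative function. We use two results of Avila \cite[Theorems 5 and 6]{Av}. The one-sided slopes of $\mathcal L$ lie in $2\pi\Z$. If $\mathcal L(0)>0$ and $\mathcal L$ is affine near $0$, then the cocycle is uniformly hyperbolic, so that $k^2$ is not in the spectrum. It thus suffices to show that $\mathcal L$ has slope zero at $0$.

This is clear if $a$ is constant. Otherwise, at $y=1/k$ the off-diagonal entries of $U_n$ are $\eps z_n^{\pm1}\exp(\mp2\frac{\rd a}{\rd\theta}(\theta_n))(1+O(1/k))$. For $n\ne n'$ the analytic function $a(\theta_n)-a(\theta_{n'})$ is nonconstant. So, by the Riemann--Lebesgue lemma, a sum of a fixed number $M$ of consecutive entries has $L^2$ norm at most $\eps(C\sqrt M+o(1))$.

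Expanding a product of length $M$ to first order gives $\mathcal L(1/k)\le C\eps M^{-1/2}+o(\eps)$. As $M$ is arbitrary, $\mathcal L(1/k)=o(1/k)$. By convexity, the right slope at $0$ is at most $k\mathcal L(1/k)=o(1)$. It therefore vanishes for large $k$.
\end{proof}

\end{document}
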